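\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\te}{\tilde{e}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
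\newtheorem{rema}[thm]{Remark}

\begin{document}

\title{The $X=M$ conjecture in untwisted affine types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one-dimensional sum of an arbitrary tensor product of Kirillov--Reshetikhin crystals equals the fermionic formula of Hatayama, Kuniba, Okado, Takagi, and Yamada. The proof is uniform over all untwisted affine types, including $E_6^{(1)}$, $E_7^{(1)}$, $E_8^{(1)}$, $F_4^{(1)}$, and $G_2^{(1)}$. It identifies the energy of a crystal element with the degree of a PBW monomial, and shows that these degrees give the grading of the fusion product.
\end{abstract}

\maketitle

\section{Introduction}

The Bethe ansatz led Kirillov and Reshetikhin \cite{KR} to an expression for Kostka polynomials as sums of products of Gaussian binomial coefficients. Hatayama, Kuniba, Okado, Takagi, and Yamada \cite{HKOTY} conjectured an extension to every untwisted affine Lie algebra; see also \cite{HKOTT}. Their \emph{$X=M$ conjecture} compares two polynomials attached to a tensor product of Kirillov--Reshetikhin (KR) modules $W^{r,s}$. The \emph{one-dimensional sum} $X$ counts classically highest elements of the corresponding crystal by their energy. The \emph{fermionic formula} $M$ is an explicit sum written in terms of the Cartan matrix.

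The conjecture was proved in type $A_n^{(1)}$ by Kirillov--Schilling--Shimozono \cite{KSS}, in type $D_n^{(1)}$ by Naoi \cite{Na12}, and in all nonexceptional types by Okado--Schilling--Scrimshaw \cite{OSS}. In the exceptional types, the results known to us restrict the tensor factors. Bijective proofs for particular factors are given in \cite{OSa,Sc}, and products of factors with $s=1$ are treated uniformly in \cite{LNSSS} by means of the quantum Bruhat graph.

Our main result, Theorem~\ref{thm:main}, is the identity $X=M$ for arbitrary factors in every untwisted type. Perfectness is neither assumed nor used. The definition of energy involves a boundary element in each factor, and we use the lowest weight element; Remark~\ref{rem:boundary} and Proposition~\ref{prop:boundary} compare this with other choices. We do not treat twisted types, and we do not construct a bijection with rigged configurations.

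The definition of $X$ requires KR modules to have crystals. These were constructed in \cite{KMN,K02,OS,Na18,BS,NS} in many cases, which leave out some nodes in types $E_7^{(1)}$, $E_8^{(1)}$, and $F_4^{(1)}$. Our argument needs global bases as well, so we construct both along the way, and the main theorem has no existence hypothesis.

The proof goes as follows. Each Weyl chamber determines a family of PBW monomials, and we apply them to the corresponding extremal vector of $W^{r,s}$. After making these vectors bar-invariant, we compare two adjacent chambers by projecting to a module attached to their common wall. The weight spaces along the edges of the weight polytope are one-dimensional, and this forces the nonzero vectors to be the same for both chambers. They form a global basis. For a tensor product, the surviving PBW monomials are indexed by the crystal, their degrees are the energies, and at $q=1$ the corresponding basis is a homogeneous basis of the fusion product. The graded character of the latter is known to be $M$ \cite{AK,DK}.

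Several of these ideas have antecedents. The passage from $X$ to $M$ through fusion products is due to Naoi \cite{Na12}, who used perfect crystals and Demazure modules. Affine PBW bases were applied to extremal weight modules by Beck--Nakajima \cite{BN}, and the reduction of changes of convex order to rank two faces underlies affine MV polytopes \cite{BKT,MT}. Our treatment of tensor products follows Lusztig \cite[Chapter~27]{L93} and Kashiwara \cite{K02}. The module $N^+$ of Section~\ref{sec:tensor} is a quantum counterpart of the global modules studied by Dumanski--Feigin \cite{DF}.

\section{Background}

Let $\Fg_0$ be a complex simple Lie algebra, with index set $I_0$, fundamental weights $\varpi_i$, and irreducible modules $L(\mu)$. Its invariant form is normalized so that long roots have square length $2$. Let $\Fg$ be the associated untwisted affine Lie algebra, with index set $I=I_0\sqcup\{0\}$, simple roots $\alpha_i$, simple coroots $h_i$, positive roots $\Delta^+$, and null root $\delta$. Its positive part is $\Fn=\Fn_0\oplus y\,\Fg_0[y]$, where $\Fn_0$ is the positive part of $\Fg_0$. The \emph{classical part} of a level-zero weight is its class modulo $\delta$.

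\subsection{Quantum affine algebras}
Set $\bK:=\bQ(q)$ and $\cA:=\bZ[q^{\pm1}]$, and let $\cA_0\subset\bK$ be the ring of functions regular at $q=0$. Let $U$ be the quantized enveloping algebra of $\Fg$, with Chevalley generators $e_i,f_i$, parameters $q_i\in\{q,q^2,q^3\}$, and coproduct
\[
e_i\mapsto e_i\otimes K_i^{-1}+1\otimes e_i,\qquad f_i\mapsto f_i\otimes1+K_i\otimes f_i.
\]
We write $U^+$ for the subalgebra generated by the $e_i$, and $U_\cA$, $U^+_\cA$ for the divided power forms.

Crystal lattices $\cL$ and the operators $\te_i,\tf_i$ are those of \cite{K91}, and $[m]$ denotes the class of $m\in\cL$ in $\cL/q\cL$. As in \cite{KMN,OS}, we allow \emph{pseudobases}, which are crystal bases defined up to sign. The associated crystal is obtained by forgetting signs. In a tensor product, $\te_i$ acts on the first factor of $b\otimes b'$ if and only if $\varphi_i(b)\ge\varepsilon_i(b')$. In particular, the first factor of $\te_i^{\max}(b\otimes b')$ is $\te_i^{\max}b$.

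Let $T_i$ be Lusztig's symmetry $T'_{i,1}$. It acts on $U$ and on integrable modules, with $T_i(um)=T_i(u)T_i(m)$. Suppose that $e_i\eta=0$ and $\langle h_i,\wt\eta\rangle=j+h$ with $j,h\ge0$. By \cite[Proposition~5.2.2]{L93},
\begin{equation}\label{eq:sl2}
e_i^{(a)}T_i\bigl(f_i^{(j)}\eta\bigr)=(-1)^j\,q_i^{\,j(h+1)}\qbin{j+a}{a}_{i}\,f_i^{(h-a)}\eta\qquad(0\le a\le h),
\end{equation}
where the binomial coefficient is the symmetric one in $q_i$. The left-hand side vanishes for $a>h$. The coefficient in \eqref{eq:sl2} has order $j(h-a+1)$ in $q_i$. Thus it equals $1$ if $j=0$, and it lies in $q\bZ[q]$ if $j>0$.

\subsection{PBW monomials}
Let $x=s_{i_1}\cdots s_{i_l}$ be a reduced expression in the affine Weyl group. Set $\beta_k:=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ and $\Inv(x):=\{\beta_1,\dots,\beta_l\}$. For $\ba\in\bZ_{\ge0}^l$, set
\[
E^{\ba}:=e_{i_1}^{(a_1)}\,T_{i_1}\bigl(e_{i_2}^{(a_2)}\bigr)\cdots T_{i_1}\cdots T_{i_{l-1}}\bigl(e_{i_l}^{(a_l)}\bigr),\qquad U^+[x]:=U^+\cap T_x(U^+).
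\]
We denote by $\Ht\ba$ the height of $\sum_ka_k\beta_k$, and by $\deg\ba$ the coefficient of $\alpha_0$ in this sum. We write $\bc\prec\ba$ if either $\Ht\bc<\Ht\ba$, or $\Ht\bc=\Ht\ba$ and $\bc$ is lexicographically larger than $\ba$.

\begin{prop}\label{prop:pbw}
The following hold.
\begin{enumerate}
\item We have $U^+_\cA=\bigoplus_{\ba}E^{\ba}\,(U^+[x]\cap U_\cA^+)$. If $\Inv(x)\subset\Inv(x')$, then $U^+[x']\subset U^+[x]$.
\item The families $\{E^\ba\}$ for two reduced expressions of $x$ are related by a matrix over $\bZ[q]$ which is a permutation matrix modulo $q$.
\item For each $\ba$, there is a bar-invariant element of $U_\cA^+$ of the form $E^\ba+\sum_{\bc\prec\ba}E^\bc u_\bc$, with $u_\bc\in U^+[x]$.
\item We have $U^+=T_i^{-1}(U^+[s_i])\oplus U^+e_i=U^+[s_i]\oplus e_iU^+$, and the isomorphism $U^+/U^+e_i\to U^+/e_iU^+$ induced by $T_i$ commutes with the bar involution.
\end{enumerate}
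\end{prop}

Part (1) is due to Kimura \cite{Ki17} and Tanisaki \cite{T}. Parts (2)--(4) express the compatibility of the braid group action with the canonical basis, due to Saito \cite{Sa} and Lusztig \cite{L96}; see also \cite{Ki12,Ki17}. The element in (3) is the canonical basis element congruent to $E^\ba$ modulo $q$.

\subsection{Kirillov--Reshetikhin modules}\label{sec:KR}
For $r\in I_0$, let $W(\varpi_r)$ be the fundamental module of \cite{K02}. It has a bar involution and a global basis, which contains its extremal vectors. For $s\ge1$, the KR module $W=W^{r,s}$ is the simple submodule generated by the product $u$ of the highest weight vectors in a suitably ordered tensor product of the twists
\[
W(\varpi_r)_{q_r^{s-1}},\ W(\varpi_r)_{q_r^{s-3}},\ \dots,\ W(\varpi_r)_{q_r^{1-s}};
\]
see \cite{KMN,OS}. We use two standard properties. First, since this list of spectral parameters is invariant under $q\mapsto q^{-1}$, the module $W$ has a bar involution fixing $u$. Second, its weights lie in the convex hull of the Weyl group orbit of $s\varpi_r$, and the weights $s\varpi_r-a\alpha_r$, $0\le a\le s$, have multiplicity one. We set $W_\cA:=U_\cA u$.

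The \emph{affinization} $W_\af=W[z^{\pm1}]$ is the $U$-module on which $e_0,f_0$ act as $ze_0,z^{-1}f_0$, and $z$ has weight $\delta$. For two KR modules, the normalized $R$-matrix is an isomorphism between $W_{1,\af}\otimes W_{2,\af}$ and $W_{2,\af}\otimes W_{1,\af}$ after extension of scalars to $\bK(z_1,z_2)$. It matches the products of the lowest weight vectors. The variable $z_j$ always stays attached to $W_j$.

\subsection{The fermionic formula and fusion products}
Fix KR modules $W_j=W^{r_j,s_j}$, $1\le j\le N$, and put $c_i:=2/(\alpha_i,\alpha_i)$. For a finitely supported family $m=(m^{(i)}_k)_{i\in I_0,\,k\ge1}$ of nonnegative integers, set
\begin{align*}
p^{(i)}_k&:=\sum_{j\,:\,r_j=i}\min(k,s_j)-\sum_{i',k'}(\alpha_i,\alpha_{i'})\min(c_{i'}k,c_ik')\,m^{(i')}_{k'},\\
\mathrm{cc}(m)&:=\frac12\sum_{i,k,i',k'}(\alpha_i,\alpha_{i'})\min(c_{i'}k,c_ik')\,m^{(i)}_km^{(i')}_{k'}.
\end{align*}
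For a dominant weight $\mu$ of $\Fg_0$, the fermionic formula is
\[
M_\mu(t):=\sum_m t^{\mathrm{cc}(m)}\prod_{i,k}\qbin{p^{(i)}_k+m^{(i)}_k}{m^{(i)}_k}_t.
\]
The sum is over all $m$ with $\sum_{i,k}k\,m^{(i)}_k\alpha_i=\sum_js_j\varpi_{r_j}-\mu$ and all $p_k^{(i)}\ge0$, and the Gaussian binomial coefficients have constant term $1$. In the notation of \cite{HKOTY}, this is $M(W,\mu,t^{-1})$.

Let $\mathsf W_j(\xi)$ be the $\Fg_0[y]$-module obtained from $W_{j,\cA}[z^{\pm1}]$ by setting $q=1$ and $z=\xi\in\mathbb C^\times$. For generic $\xi_1,\dots,\xi_N$, the module $\bigotimes_j\mathsf W_j(\xi_j)$ is generated by the product of the highest weight vectors. Equivalently, it is generated over $\Fn$ by the product $v$ of the lowest weight vectors. Let $\mathsf F_k$ be the span of the vectors $uv$, where $u\in U(\Fn)$ has degree at most $k$ in $y$. The associated graded module is the \emph{fusion product} of Feigin--Loktev \cite{FL}.

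\begin{thm}[\cite{AK,DK}]\label{thm:fusion}
We have $\sum_{k\ge0}t^k\ch(\mathsf F_k/\mathsf F_{k-1})=\sum_\mu M_\mu(t)\ch L(\mu)$.
\end{thm}

This theorem also relies on \cite{Ch,Nak,H}; see \cite{Na12} for its use in the present context.

\section{The $X=M$ theorem}

The following statement provides the objects needed to define $X$. It is proved in Sections~\ref{sec:part1} and~\ref{sec:energy}.

\begin{thm}\label{thm:crystal}
\textup{(1)} Every KR module $W^{r,s}$ has a crystal pseudobase.

\textup{(2)} Let $B_1,B_2$ be the crystals of two KR modules, with elements $v_1,v_2$ of lowest weight. There is a unique isomorphism of crystals $R:B_{1,\af}\otimes B_{2,\af}\to B_{2,\af}\otimes B_{1,\af}$ which commutes with $z_1,z_2$ and sends $v_1\otimes v_2$ to $v_2\otimes v_1$.
\end{thm}

Here $B_\af=\{z^kb\mid k\in\bZ,\ b\in B\}$. The \emph{local energy} $H$ is defined by
\begin{equation}\label{eq:H}
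R(b_1\otimes b_2)=z^{-H(b_1\otimes b_2)}\,\tilde b_2\otimes z^{H(b_1\otimes b_2)}\,\tilde b_1\qquad(b_j,\tilde b_j\in B_j).
\end{equation}
Let $B_j$ be the crystal of $W_j$, and let $b=b_1\otimes\cdots\otimes b_N\in B:=B_1\otimes\cdots\otimes B_N$. For $i\le j$, move the $j$-th factor to position $i$ by means of $R$, and call the resulting element $b_j^{(i)}\in B_j$. The \emph{energy} and the one-dimensional sum are
\begin{equation}\label{eq:D}
D(b):=\sum_{j}H\bigl(v_j\otimes b_j^{(1)}\bigr)+\sum_{i<j}H\bigl(b_i\otimes b_j^{(i+1)}\bigr),\qquad
X_\mu(t):=\sum_{\substack{b\in B,\ \wt b=\mu\\ \te_ib=0\ (i\in I_0)}}t^{D(b)}.
\end{equation}

\begin{thm}\label{thm:main}
Let $\Fg$ be of any untwisted affine type, and let $W_1,\dots,W_N$ be arbitrary KR modules. Then $X_\mu(t)=M_\mu(t)$ for every dominant weight $\mu$.
\end{thm}

\begin{rema}\label{rem:boundary}
Our $H$ is the negative of that in \cite{HKOTY,HKOTT}, which accounts for $t^{-1}$ above. In \cite{HKOTT}, the first sum in \eqref{eq:D} is written with a boundary element $b_j^\natural$ such that $\varphi(b_j^\natural)=\operatorname{lev}(B_j)\Lambda_0$, whose existence is part of the conjectural framework there. We use $v_j$, which is always available, and for which $\varphi(v_j)$ is also a multiple of $\Lambda_0$. By Proposition~\ref{prop:boundary}, every choice of boundary elements for which the identity holds with one tensor factor gives the same function $D$, up to an additive constant. In particular, the two definitions agree in the nonexceptional types.
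\end{rema}

\begin{exa}
Let $\Fg$ be of type $A_1^{(1)}$, and let $B_1=B_2=\{1,2\}$ be the crystal of $W^{1,1}$, so that $v=2\otimes2$. For $b\in B_1\otimes B_2$, record $a_1=\varphi_1(b)$, apply $\te_1^{\max}$, record $a_2=\varphi_0$ of the result, apply $\te_0^{\max}$, and so on. The roots of the word $(1,0,1,\dots)$ are $\alpha_1,\alpha_1+\delta,\dots$, and we obtain the following table.
\[
\begin{array}{|c|cccc|}\hline
b&2\otimes2&2\otimes1&1\otimes1&1\otimes2\\ \hline
\ba&(0,0,0,\dots)&(1,0,0,\dots)&(2,0,0,\dots)&(0,1,0,\dots)\\
\deg\ba=D(b)&0&0&0&1\\ \hline
\end{array}
\]
Hence $X_{2\varpi_1}=1=M_{2\varpi_1}$ and $X_0=t=M_0$. We will see that $\deg\ba=D(b)$ holds in general.
\end{exa}

\section{Global bases of Kirillov--Reshetikhin modules}

\subsection{Some lemmas on PBW monomials}\label{sec:lemmas}
We regard a real coweight $\zeta$ of $\Fg_0$ as a linear function on level-zero weights which vanishes on $\delta$. Set $\Delta(\zeta):=\{\beta\in\Delta^+\mid\zeta(\beta)>0\}$. A \emph{$\zeta$-word} is a reduced word $(i_1,i_2,\dots)$, infinite unless $\zeta=0$, whose roots $\beta_k$ exhaust $\Delta(\zeta)$. One is obtained by repeating a reduced word of a suitable translation. If $\zeta(\alpha_i)>0$, then $(i,i_2,i_3,\dots)$ is a $\zeta$-word if and only if $(i_2,i_3,\dots)$ is an $s_i\zeta$-word. Consequently, every reduced word of an element $x$ with $\Inv(x)\subset\Delta(\zeta)$ extends to a $\zeta$-word. For a $\zeta$-word, $E^\ba$ is defined for all finitely supported $\ba$, and we write $\ba':=(a_2,a_3,\dots)$.

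Let $U^+[\zeta]$ be the intersection of the $U^+[x]$ with $\Inv(x)\subset\Delta(\zeta)$. By Proposition~\ref{prop:pbw}\,(1), it agrees with $U^+[x]$ in heights at most $h$ as soon as $\Inv(x)$ contains all roots of $\Delta(\zeta)$ of height at most $h$. Hence $U^+=\bigoplus_\ba E^\ba U^+[\zeta]$, and likewise over $\cA$. Comparing characters, we see that the weights $\nu$ of $U^+[\zeta]$ are sums of roots in $\Delta^+\setminus\Delta(\zeta)$, so that $\zeta(\nu)\le0$.

In this subsection, $V$ is a tensor product of affinizations of KR modules. Let $V_\zeta$ be the sum of the weight spaces of $V$ on which $\zeta$ is minimal. If $\zeta$ is regular, then $V_\zeta$ is free of rank one over $\bK[z_1^{\pm1},\dots,z_N^{\pm1}]$. For a weight vector $v\in V_\zeta$ and $i=i_1$, put $v':=T_i^{-1}v\in V_{s_i\zeta}$. Since $f_iv=0$, the vector $v'$ is the highest nonzero divided power $e_i^{(n)}v$, and
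\begin{equation}\label{eq:rec}
E^\ba v=e_i^{(a_1)}T_i\bigl(E^{\ba'}v'\bigr).
\end{equation}

\begin{lem}\label{lem:reduction}
Let $\zeta$ be regular, let $\cL$ be a crystal lattice of $V$ stable under all $z_j^{\pm1}$, and let $v\in V_\zeta$ be a weight vector in $\cL\setminus q\cL$. Put $i=i_1$.
\begin{enumerate}
\item We have $E^\ba v\in\cL$. Let $b'$ be the component of $[E^{\ba'}v']$ in $\ker\te_i$ with respect to the $i$-string decomposition, and let $n=\langle h_i,\wt E^{\ba'}v'\rangle$. Then $[E^\ba v]=\tf_i^{\,n-a_1}b'$ if $a_1\le n$, and $[E^\ba v]=0$ otherwise.
\item The nonzero classes $z^\bn[E^\ba v]$, $\bn\in\bZ^N$, are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:sl2} and \eqref{eq:rec}, by induction on the position of the last nonzero entry of $\ba$. For (2), let $\pi_{i,a}$ be the linear operator on $\cL/q\cL$ which projects onto the part with $\varphi_i=a$ and then applies $\te_i^{\max}$. If $[E^\ba v]\ne0$, then $\pi_{i,a}[E^\ba v]=\delta_{a,a_1}b'$. We will apply (2) only when each class $[E^{\ba'}v']$ has a definite value of $\varepsilon_i$, at every step of the word, and we include this in the hypothesis of (2). Then $b'=[E^{\ba'}v']$. For large $k$, the composite $\pi_{i_k,a_k}\cdots\pi_{i_1,a_1}$ therefore kills all terms of a given linear relation except those indexed by $\ba$. It sends these to the independent classes $z^\bn[T_{i_k}^{-1}\cdots T_{i_1}^{-1}v]$.
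\end{proof}

\begin{dfn}
A \emph{based face} is a subspace $F\subset V_\zeta$ together with a basis $\Gamma$ of weight vectors, subject to the following condition. For every homogeneous $u\in U_\cA^+$ with $\zeta(\wt u)\le0$, we have $u\Gamma\subset\cA\Gamma$, and the matrix of $\bar u$ in the basis $\Gamma$ is obtained from that of $u$ by $q\mapsto q^{-1}$. We then set $\cI(F):=U^+\otimes_{U^+[\zeta]}F$.
\end{dfn}

The module $\cI(F)$ maps naturally to $V$. It has the basis $\{E^\ba\otimes g\mid g\in\Gamma\}$, whose $\bZ[q]$-span we denote by $\cI(F)_+$.

\begin{lem}\label{lem:canonical}
Let $(F,\Gamma)$ be a based face.
\begin{enumerate}
\item We have $u\otimes m=1\otimes um$ whenever $\zeta(\wt u)\le0$. The rule $\overline{u\otimes g}=\bar u\otimes g$, $g\in\Gamma$, defines an involution of $\cI(F)$.
\item Zero is the only bar-invariant element of $q\cI(F)_+$. There is a unique bar-invariant element $C(\ba,g)\in E^\ba\otimes g+q\cI(F)_+$. These \emph{canonical elements} form a $\bZ[q]$-basis of $\cI(F)_+$, and this basis is independent of the $\zeta$-word.
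\item The element $C(\ba,g)$ involves only vectors $E^\bc\otimes g'$ with $c_1\ge a_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $u=\sum_\ba E^\ba u_\ba$ with $u_\ba\in U^+[\zeta]$. For $\ba\ne0$ we have $\zeta(\wt u_\ba)<0$, so $u_\ba$ kills $V_\zeta$. This gives the first assertion. Thus $\cI(F)$ is the quotient of $U^+\otimes_\bK F$ by the submodule generated by all $u\otimes m-1\otimes um$ with $\zeta(\wt u)\le0$, and this submodule is bar-stable.

(2) By Proposition~\ref{prop:pbw}\,(3), the involution is unitriangular over $\cA$ with respect to $\prec$. Only finitely many $\bc$ satisfy $\bc\prec\ba$, so the usual Kazhdan--Lusztig argument \cite[Lemma~24.2.1]{L93} applies. Finite initial segments of two $\zeta$-words can be extended to reduced words of a single element $x$ with $\Inv(x)\subset\Delta(\zeta)$. Independence of the word then follows from Proposition~\ref{prop:pbw}\,(2).

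(3) The vectors with $c_1\ge a_1$ span the bar-stable subspace $e_{i_1}^{a_1}\cI(F)$, and the construction in (2) can be carried out inside it.
\end{proof}

\subsection{Crossing a wall}
For the rest of this section, $V=W^{r,s}_\af$ and $V_\cA=W^{r,s}_\cA[z^{\pm1}]$.

\begin{lem}\label{lem:edge}
Suppose that $\zeta$ lies on at most one root hyperplane. Then $V_\zeta\cap V_\cA$ has an $\cA$-basis $\Gamma_\zeta$ of bar-invariant weight vectors, which is unique up to signs. Moreover, the following hold up to signs.
\begin{enumerate}
\item If $\zeta(\alpha_i)>0$, then $T_i\Gamma_{s_i\zeta}=\Gamma_\zeta$.
\item If $\zeta(\alpha_i)=0$, then $\Gamma_\zeta$ consists of the nonzero vectors $z^kf_i^{(j)}\eta$, for one vector $\eta$ with $e_i\eta=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The classical weights of $V_\zeta$ lie on a vertex or an edge of the weight polytope. Every edge is conjugate to the segment from $s\varpi_r$ to $s\varpi_r-s\alpha_r$. So the weight spaces of $V_\zeta$ are one-dimensional, which gives uniqueness.

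If $\zeta(\alpha_i)>0$, then $e_i$ kills $V_{s_i\zeta}$. On each weight space, $T_i:V_{s_i\zeta}\to V_\zeta$ is then a divided power of $f_i$, and its inverse is a divided power of $e_i$. Both maps preserve integrality and bar-invariance. This proves (1), and reduces existence to the highest weight vertex and to edges parallel to a simple root.

Recall the embedding of $W^{r,s}$ in a product of $s$ fundamental modules. It sends $W_\cA^{r,s}$ into the $\cA$-span of the products of global basis vectors. The highest weight vector is one such product, which settles all vertices. For an edge parallel to $\alpha_i$, let $\eta$ be the basis vector at its upper end. Up to a unit, $\eta=\eta_1^{\otimes s}$, with $\eta_1$ extremal and $\langle h_i,\wt\eta_1\rangle=1$. The coefficient of $(f_i\eta_1)^{\otimes j}\otimes\eta_1^{\otimes(s-j)}$ in $f_i^{(j)}\eta$ is a unit of $\cA$. Hence the bar-invariant vector $f_i^{(j)}\eta$ generates its weight space in $V_\cA$.
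\end{proof}

For such $\zeta$, the pair $(V_\zeta,\Gamma_\zeta)$ is a based face. We write $\cI_\zeta:=\cI(V_\zeta)$, and let $\cG_\zeta\subset V$ be the set of nonzero images of the elements $\pm C(\ba,g)$. These vectors are bar-invariant.

\begin{prop}\label{prop:wall}
Let $\zeta$ be regular, and let $\omega$ be a generic point of a wall of its chamber. Up to signs, the natural map $\cI_\zeta\to\cI_\omega$ sends a subset of the canonical basis bijectively onto the canonical basis, and sends the remaining elements to zero. Consequently, $\cG:=\cG_\zeta$ does not depend on $\zeta$.
\end{prop}

\begin{proof}
The map exists because $U^+[\zeta]\subset U^+[\omega]$ and $V_\zeta\subset V_\omega$, and it commutes with the bar involutions. By Lemma~\ref{lem:canonical}\,(2), it suffices to show that it preserves the $\bZ[q]$-lattices and has the stated effect on the PBW bases modulo $q$. We check this for $\Ht\ba\le h$, where $h$ is arbitrarily large. The words may be chosen depending on $h$.

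We have $\Delta(\zeta)=\Delta(\omega)\sqcup\{\gamma+k\delta\mid k\ge0\}$ for a root $\gamma$, and $\gamma$ precedes the other roots $\gamma+k\delta$ in every $\zeta$-word. Take an initial segment of an $\omega$-word which contains all roots of $\Delta(\omega)$ of height at most $h$, and extend it to a $\zeta$-word. If $\Ht\ba\le h$, then $E^\ba=E^{\bc}E^{\mathbf d}$, where $\bc$ is supported on the initial segment and $\mathbf d$ on the roots $\gamma+k\delta$. For $v\in\Gamma_\zeta$, the image of $E^\ba\otimes v$ is $E^\bc\otimes E^{\mathbf d}v$.

We compute $E^{\mathbf d}v$ by iterating \eqref{eq:rec}. This applies the operators $e_{i_k}^{(d_k)}T_{i_k}$, in decreasing order of $k$, to an extremal basis vector. If $\omega(\beta_k)>0$, then $d_k=0$, and the $k$-th operator matches the bases of two faces by Lemma~\ref{lem:edge}\,(1). If $\omega(\beta_k)=0$, it acts on the basis in Lemma~\ref{lem:edge}\,(2) by \eqref{eq:sl2}. Hence $E^{\mathbf d}v\in\bZ[q]\Gamma_\omega$.

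Consider the step with $\beta_k=\gamma$. By comparing classical weights, we see that its input can be at the top of an $i_k$-string only if $d_l=0$ for all $l>k$. In all other cases, $E^{\mathbf d}v\in q\bZ[q]\Gamma_\omega$. When $\mathbf d$ is supported on $\gamma$, the nonzero vectors $E^{\mathbf d}v$, $v\in\Gamma_\zeta$, run exactly once through $\Gamma_\omega$, up to signs. This proves the first assertion.

It follows that $\cG_\zeta=\cG_\omega$. Any two chambers are connected by a sequence of wall crossings, which gives the second assertion.
\end{proof}

\begin{lem}\label{lem:finite}
The set $\cG$ spans $V_\cA$ over $\cA$, and it has finitely many elements of each weight.
\end{lem}

\begin{proof}
For every regular $\zeta$, the span $V'$ of $\cG$ equals $\sum_\ba\cA E^\ba\Gamma_\zeta=U_\cA^+\Gamma_\zeta$. Choosing a word which starts with $i$, we see from \eqref{eq:rec} that $T_iV'\subset V'$. The operator $T_i^2$ is diagonalizable with finitely many eigenvalues, all of them units of $\cA$. So $V'$ is stable under $T_i^{-1}$, and hence under all $f_i^{(a)}$. Thus $V'=V_\cA$.

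Now let $\zeta$ be regular dominant, let $v\in\Gamma_\zeta$, and let $\omega_i$, $i\in I_0$, be generic points of the walls of the dominant chamber. The subspace $\bK[z]v$ is a based face, so the elements $C(\ba,v)$ form an $\cA[z]$-basis of $\bigoplus_\ba\cA[z]\,E^\ba\otimes v$. Let $Q$ be the quotient of this $U^+_\cA$-module by the multiples of $z$ and by the kernels of the maps to the $\cI_{\omega_i}$. By Proposition~\ref{prop:wall}, $Q$ is free over $\cA$ on those $C(\ba,v)$ which are killed by none of these maps.

For $k\ge1$, let $E$ be the PBW root vector of weight $\alpha_i+k\delta$. By Lemmas~\ref{lem:canonical}\,(1) and~\ref{lem:edge}, the element $E\otimes v-cz^ke_i\otimes v$ maps to zero in $\cI_{\omega_i}$ for some $c\in\cA$. Therefore the specialization of $Q$ at $q=1$ is a cyclic $\Fn_0[y]$-module whose generator is killed by all $e_i\otimes y^k$ with $i\in I_0$ and $k\ge1$. These elements generate a subalgebra of finite codimension in $\Fn_0[y]$. So $Q$ has finite rank in each classical weight, and the lemma follows.
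\end{proof}

\subsection{Construction of the global basis: Part 1}\label{sec:part1}
Let $\cL$ be the $\cA_0$-span of $\cG$, and let $\cB$ be the set of nonzero classes $[g]$, $g\in\cG$. By Lemma~\ref{lem:finite}, $\cL$ is a lattice in $V$. For every regular $\zeta$ and every $\zeta$-word, $\cL$ is spanned by the vectors $E^\ba v$ with $v\in\pm\Gamma_\zeta$, and $\cB$ consists of their nonzero classes. In particular, $\cL\cap V_\zeta=\cA_0\Gamma_\zeta$.

\begin{proof}[Proof of Theorem~\ref{thm:crystal}\,(1)]
We show that $(\cL,\cB)$ is a crystal pseudobase of $V$. Since it is stable under $z^{\pm1}$, it then descends to $W^{r,s}=V/(z-1)V$. Fix $i\in I$, and choose a word which starts with $i$. By \eqref{eq:rec},
\begin{equation}\label{eq:L}
\cL=\sum_{a\ge0}e_i^{(a)}T_i\cL.
\end{equation}

Let $\mu$ be a weight with $n=\langle h_i,\mu\rangle\ge0$. The operator $e_i^{(n)}T_i$ preserves $\cL_\mu$. By \eqref{eq:sl2}, it is the identity on $\ker e_i$, and it acts on the other isotypic components by scalars in $q\bZ[q]$. Hence the projection of $V_\mu$ onto $\ker e_i$ is a polynomial in this operator with coefficients in $\cA_0$, and so it preserves $\cL_\mu$.

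For $0\le j\le n$, let $\Lambda_j\subset V_\mu\cap\ker e_i$ consist of those $\eta$ for which $f_i^{(j)}\eta$ is an isotypic component of an element of $\cL$. We have just seen that $\Lambda_0\subset\cL$, and then $f_i^{(j)}\Lambda_0=e_i^{(n-j)}T_i\Lambda_0\subset\cL$. On the other hand, \eqref{eq:sl2} and \eqref{eq:L} give $\sum_j\Lambda_j\subset\Lambda_0+q\sum_j\Lambda_j$. By Nakayama's lemma, $\Lambda_j=\Lambda_0$ for all $j$. Thus $\cL$ is a crystal lattice.

By Lemma~\ref{lem:reduction}\,(1), every element of $\cB$ lies in $\tf_i^{\,j}(\ker\te_i)$ for some $j$, so it has a definite value of $\varepsilon_i$. The same lemma now shows that $\cB$ is the union of the complete $i$-strings through $\cB\cap\ker\te_i$. This holds for all $i$, so Lemma~\ref{lem:reduction}\,(2) applies, and $\cB$ is a basis of $\cL/q\cL$ up to signs.
\end{proof}

\begin{rema}
Suppose that $(\cL',\cB')$ is another crystal pseudobase, normalized in the same way at the highest weight. Lemma~\ref{lem:reduction} shows that $\cL\subset\cL'$, and that the induced map $\cL/q\cL\to\cL'/q\cL'$ sends $\cB$ into $\cB'\cup\{0\}$. The operators $\pi_{i,a}$ show that this map is injective. So $(\cL',\cB')=(\cL,\cB)$, and our crystals agree with those constructed previously.
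\end{rema}

Each $b\in\cB$ is the class of exactly one element $G(b)\in\cG$. Using a word which starts with $i$, we obtain from Lemmas~\ref{lem:reduction}\,(1) and~\ref{lem:canonical}\,(3) that
\begin{equation}\label{eq:filt}
G(b)\in\sum_{a\ge\varphi_i(b)}e_i^{(a)}V_\cA\qquad\text{for every }i\in I.
\end{equation}

\subsection{Construction of the global basis: Part 2}
It remains to show that $\cG$ has no further elements.

\begin{thm}\label{thm:global}
We have $\cG\cap q\cL=\emptyset$. Hence the vectors $G(b)$, taken up to sign, form a bar-invariant $\cA$-basis of $V_\cA$ and an $\cA_0$-basis of $\cL$.
\end{thm}

\begin{lem}\label{lem:shift}
Let $\zeta$ be regular, $v\in\Gamma_\zeta$, $i=i_1$, and $a_1=0$. Let $g,g'\in V$ be the images of $C(\ba,v)$ and $C(\ba',v')$. Then $g-T_ig'\in\sum_{a\ge1}e_i^{(a)}V_\cA$.
\end{lem}

\begin{proof}
Define a $\bK[z^{\pm1}]$-linear isomorphism $\tau:\cI_{s_i\zeta}\to\cI_\zeta/e_i\cI_\zeta$ by $E^{\bc'}\otimes v'\mapsto T_i(E^{\bc'})\otimes v$. Let $u\in T_i^{-1}(U^+[s_i])$. In the expansion $T_iu=\sum_\bc E^\bc u_\bc$ with $u_\bc\in U^+[\zeta]$, only terms with $c_1=0$ occur, and $T_i^{-1}u_\bc\in U^+[s_i\zeta]$. It follows that $\tau(u\otimes v')=T_i(u)\otimes v$.

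Since $e_i\otimes v'=0$, Proposition~\ref{prop:pbw}\,(4) shows that $\tau$ commutes with the bar involutions. By uniqueness of canonical elements, $\tau(C(\ba',v'))$ is the class of $C(\ba,v)$. So the terms of $C(\ba,v)$ with $c_1=0$ add up to $T_ig'$ in $V$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
We argue by descending induction on the norm of the classical part of the weight $\mu$. For $i$ with $\langle h_i,\mu\rangle\le0$, set
\[
P_{i,\mu}:=\sum_{a\ge1}e_i^{(a)}V_{\cA,\mu-a\alpha_i}.
\]
The weights $\mu-a\alpha_i$ have larger norm than $\mu$, so the theorem holds for them.

\emph{Step} 1: \emph{a bar-invariant element $g\in P_{i,\mu}\cap q\cL$ is zero.} This is a version of \cite[Lemma~7.1.1]{K91}. By \eqref{eq:filt} and descending induction on $a$, the module $P_{i,\mu}$ is spanned by the vectors $e_i^{(a)}G(b)$ with $a\ge1$, $\wt b=\mu-a\alpha_i$, and $\varphi_i(b)=0$. Project onto the $i$-isotypic component with lowest weight $\mu-a\alpha_i$. The spanning vectors with exponent larger than $a$ go to zero. Those with exponent $a$ go to elements of $\cL$ with the independent classes $\te_i^{\,a}b$.

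So the spanning vectors, taken up to sign, are independent, and the coefficients of $g$ are bar-invariant. If $g\ne0$, the coefficients for the least exponent that occurs also lie in $q\bZ[q]$. This is impossible.

\emph{Step} 2. Every element of $\cG$ of weight $\mu$ is, up to sign, the image $g$ of some $C(\ba,v)$, where the regular coweight $\zeta$ can be chosen freely. We choose it so that $(\mu,\beta)\le0$ for all $\beta\in\Delta(\zeta)$. This condition is inherited by $(s_{i_1}\mu,s_{i_1}\zeta)$. We show that $g\in q\cL$ implies $g=0$, for all such pairs with $\mu$ of the given norm, by induction on the position of the first nonzero entry of $\ba$. Note that $\ba\ne0$, since $v\notin q\cL$. Put $i=i_1$. By Step~1, it suffices to show that $g\in P_{i,\mu}$.

\emph{Case} 1: $a_1>0$. This follows from Lemma~\ref{lem:canonical}\,(3).

\emph{Case} 2: $a_1=0$. By Lemma~\ref{lem:shift}, we need to show that $T_ig'\in P_{i,\mu}$. If $g'\in q\cL$, then $g'=0$ by induction. Otherwise $g'=G(b')$ for some $b'\in\cB$. Since $[E^\ba v]=0$, Lemma~\ref{lem:reduction}\,(1) gives $\varepsilon_i(b')>0$, that is, $\varphi_i(b')>\langle h_i,s_i\mu\rangle$. By \eqref{eq:filt}, $g'$ lies in the module generated by the spaces $V_{\cA,\mu-a\alpha_i}$, $a\ge1$, under the divided powers of $e_i$. This module is also stable under the divided powers of $f_i$, and hence under $T_i$. Its component of weight $\mu$ is $P_{i,\mu}$, which completes the proof.
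\end{proof}

\section{Tensor products}\label{sec:tensor}

Let $V=W_{1,\af}\otimes\cdots\otimes W_{N,\af}$, with the tensor product pseudobase $(\cL,\cB)$, and write $G(b):=G(b_1)\otimes\cdots\otimes G(b_N)$. Fix a regular dominant $\zeta$ and a $\zeta$-word, and let $v=v_1\otimes\cdots\otimes v_N$. By Lemma~\ref{lem:reduction}\,(1), each class $[E^\ba v]$ lies in $\cB\cup\{0\}$, so part (2) of that lemma applies. Set
\[
S:=\{\ba\mid[E^\ba v]\ne0\},\qquad N^+:=U_\cA^+[z_1,\dots,z_N]\,v.
\]

\subsection{A basis of the fusion product}
For $b,b'\in\cB$ of the same weight, write $b<b'$ if the sums $\sum_{j\le k}(\wt b_j'-\wt b_j)$, $1\le k<N$, lie in $\sum_{i\in I}\bZ_{\ge0}\alpha_i$ and are not all zero.

\begin{prop}\label{prop:free}
The module $N^+$ is free over $\cA[z_1,\dots,z_N]$. It has a basis $\{c(\ba)\mid\ba\in S\}$ such that $c(\ba)\in G(b)+\sum_{b'>b}q\bZ[q]\,G(b')$, where $b=[E^\ba v]$.
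\end{prop}

\begin{proof}
We use the normalized bar involution of \cite{K02}. Composing the bar involutions of the factors with the quasi-$R$-matrix gives a semilinear map $\Psi$ from $V$ to its completion with respect to $<$. It commutes with the $z_j$, it satisfies $\Psi(um)=\bar u\,\Psi(m)$, and $\Psi(G(b))-G(b)$ involves only vectors $G(b')$ with $b'>b$. For weight reasons, $\Psi(v)=\phi v$, where $\phi$ is a power series in the ratios $z_j/z_{j+1}$ with constant term $1$. Replacing $\Psi$ by $\phi^{-1}\Psi$, we keep all these properties and obtain $\Psi(v)=v$.

It follows that $\bK[z_1,\dots,z_N]\,v$, with its monomial basis, is a based face. Let $c(\ba)\in V$ be the image of $C(\ba,v)$, for arbitrary $\ba$. These vectors span $N^+$ over $\cA[z_1,\dots,z_N]$, and they are fixed by $\Psi$. By Theorem~\ref{thm:global} and Lemma~\ref{lem:reduction}, they are $\bZ[q]$-combinations of the $G(b)$, and $[c(\ba)]=[E^\ba v]$.

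If $b$ is minimal among the elements occurring in $c(\ba)$, then its coefficient is bar-invariant, and so it is a nonzero integer. Therefore $c(\ba)=0$ for $\ba\notin S$, while for $\ba\in S$ the only minimal element is $[E^\ba v]$. Freeness follows from Lemma~\ref{lem:reduction}\,(2).
\end{proof}

\begin{prop}\label{prop:character}
The map $\ba\mapsto[E^\ba v]$, followed by forgetting signs and powers of the $z_j$, is a bijection from $S$ to $B=B_1\otimes\cdots\otimes B_N$. If $b\mapsto\ba(b)$ denotes its inverse, then
\begin{equation}\label{eq:char}
\sum_{b\in B}t^{\deg\ba(b)}e^{\wt b}=\sum_\mu M_\mu(t)\ch L(\mu).
\end{equation}
\end{prop}

\begin{proof}
The map is injective by Lemma~\ref{lem:reduction}\,(2). Specialize $q=1$ and $z_j=\xi_j$. The image of $N^+$ is $U(\Fn)v=\bigotimes_j\mathsf W_j(\xi_j)$, which has dimension $|B|$. It is spanned by the images of the $c(\ba)$, $\ba\in S$. Hence $|S|=|B|$, and these images form a basis.

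Grade $N^+$ by giving degree one to $e_0$ and to the $z_j$, and degree zero to the other $e_i$. Then $c(\ba)$ is homogeneous of degree $\deg\ba$, and $\mathsf F_k$ is spanned by the image of the part of degree at most $k$. By Proposition~\ref{prop:free}, $\mathsf F_k$ has as a basis the images of the $c(\ba)$ with $\deg\ba\le k$. Now apply Theorem~\ref{thm:fusion}.
\end{proof}

\subsection{Proof of the $X=M$ theorem}\label{sec:energy}
From now on we ignore signs. By Proposition~\ref{prop:character}, each $b\in\cB$ can be written uniquely as $z^{\bn(b)}[E^\ba v]$, with $\ba\in S$ and $\bn(b)=(n_1(b),\dots,n_N(b))\in\bZ^N$. By Lemma~\ref{lem:reduction}\,(1), the vector $\bn(b)$ is characterized by
\begin{equation}\label{eq:n}
\te_{i_k}^{\max}\cdots\te_{i_1}^{\max}\,b=z^{\bn(b)}\,\te_{i_k}^{\max}\cdots\te_{i_1}^{\max}\,v\qquad\text{for all large }k.
\end{equation}
In particular, $B$ is connected. For a single factor, we write $n(b)$ for $\bn(b)$.

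\begin{proof}[Proof of Theorem~\ref{thm:crystal}\,(2)]
Let $\mathcal O$ be the localization of $\cA_0[z_1^{\pm1},z_2^{\pm1}]$ at the prime ideal $(q)$. By Proposition~\ref{prop:character} and Nakayama's lemma, the vectors $E^\ba v$ span $\mathcal O\cL$, for either order of the two factors. The normalized $R$-matrix sends $E^\ba(v_1\otimes v_2)$ to $E^\ba(v_2\otimes v_1)$. So it identifies the two $\mathcal O$-lattices, and modulo $q$ it matches the nonzero classes $z^\bn[E^\ba v]$. This gives $R$. Uniqueness follows from \eqref{eq:n}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We regard $b\in B$ as an element of $\cB$ in which no power of any $z_j$ appears. Comparing the coefficients of $\delta$ in the weights, we obtain
\begin{equation}\label{eq:deg}
\deg\ba(b)=-\sum_jn_j(b).
\end{equation}

Two properties follow from \eqref{eq:n}. First, the exponent $n_j$ attached to $W_j$ does not change when $R$ is applied to two adjacent factors. Second, the exponent attached to the leftmost factor equals the value of $n$ on that factor, by the tensor product rule. Moving the $j$-th factor to the left and using \eqref{eq:H}, we find
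\begin{equation}\label{eq:nj}
n_j(b)=n\bigl(b_j^{(1)}\bigr)-\sum_{i<j}H\bigl(b_i\otimes b_j^{(i+1)}\bigr).
\end{equation}

It remains to compute $n$ on a single crystal $B_j$. Since $B_j\otimes B_j$ is connected, $R$ induces the identity on it. Thus \eqref{eq:nj} gives $n_2(v_j\otimes b')=-H(v_j\otimes b')$ for $b'\in B_j$. On the other hand, at each step of \eqref{eq:n} for $v_j\otimes b'$, the first factor is an extremal element with $\varphi_{i_k}=0$. So $\te_{i_k}^{\max}$ acts as $\te_{i_k}^{\max}$ on both factors, and $n_2(v_j\otimes b')=n(b')$. Therefore
\begin{equation}\label{eq:single}
n(b')=-H(v_j\otimes b').
\end{equation}

Equations \eqref{eq:deg}, \eqref{eq:nj}, and \eqref{eq:single} give $\deg\ba(b)=D(b)$. For $i\in I_0$, the operator $\te_i$ commutes with $R$ and does not change powers of the $z_j$, and $\varphi_i(v_j)=0$. So \eqref{eq:single}, and hence each $n_j$, is constant on classical components. The left-hand side of \eqref{eq:char} is therefore $\sum_\mu X_\mu(t)\ch L(\mu)$, which proves the theorem.
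\end{proof}

\subsection{The choice of the boundary element}
Finally, we justify the assertion in Remark~\ref{rem:boundary}.

\begin{prop}\label{prop:boundary}
Let $B$ be a single KR crystal with lowest weight element $v$, and let $b^\natural\in B$ be arbitrary. Set $D^\natural(b):=H(b^\natural\otimes b)-H(b^\natural\otimes v)$. Then $D^\natural(b)\le D(b)$ for all $b\in B$. Consequently, $\sum_bt^{D^\natural(b)}e^{\wt b}=\sum_\mu M_\mu(t)\ch L(\mu)$ holds if and only if $D^\natural=D$.
\end{prop}

\begin{proof}
We work in the tensor square. Put $b_0:=z^{D(b^\natural)}b^\natural$ and $d:=D(b^\natural)+H(b^\natural\otimes v)$. By \eqref{eq:nj} and \eqref{eq:single},
\[
\bn(b_0\otimes z^kb)=\bigl(0,\ k-d-D^\natural(b)\bigr).
\]
In particular, $b_0\otimes z^dv=[E^\ba(v\otimes v)]$ for some $\ba\in S$.

By Proposition~\ref{prop:free} for one factor, there is $x\in U^+_\cA[z]$, homogeneous in weight, with $xv=z^{D(b)}G(b)$. Let it act on the tensor square with $z=z_2$. Then $x\,c(\ba)\in N^+$ equals $G(b_0\otimes z^{d+D(b)}b)$ plus terms which are larger with respect to $<$. By the triangularity in Proposition~\ref{prop:free}, the element $b_0\otimes z^{d+D(b)}b$ has $n_2\ge0$, that is, $D(b)\ge D^\natural(b)$. The last assertion follows from Theorem~\ref{thm:main} by comparing derivatives at $t=1$.
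\end{proof}

\end{document}
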